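\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cI{\mathcal{I}}
\newcommand\Id{\mathrm{Id}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Drift in $L_{2d-1}$]
{Elliptic and stochastic equations with measurable
diffusion and drift in $L_{2d-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study It\^o equations with generator $a^{ij}D_{ij}+b^{i}D_{i}$ in
$\bR^{d}$, $d\geq3$, where $a$ is bounded, uniformly nondegenerate, and
only measurable. We prove that a drift in $L_{p}$ has no effect on weak
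uniqueness if $p\geq 2d-1$. For every $p<2d-1$, a drift with arbitrarily
small $L_{p}$-norm can destroy weak uniqueness, and can also restore it.
The same exponent separates Lipschitz dependence of solutions of elliptic
equations on the drift from the absence of a uniform modulus of continuity.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is Krylov's paper \cite{Kr22}. It treats operators
$$
L=a^{ij}(x)D_{ij}+b^{i}(x)D_{i},
$$
also with a zeroth-order term, in which $a$ has small mean oscillation and
$b$ is small in a Morrey class containing $L_{d}$. Solvability in
$W^{2}_{p}$ is proved there, together with weak uniqueness for
\begin{equation}\label{sde}
x_{t}=x+\int_{0}^{t}\sqrt{2a(x_{s})}\,dw_{s}+\int_{0}^{t}b(x_{s})\,ds
\end{equation}
among solutions satisfying an Aleksandrov type estimate. See also
\cite{Kr21c} and \cite{Kr26}. In this approach the drift is absorbed by a
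$W^{2}_{p}$-estimate for the principal part.

Much of the theory needs no such estimate. If $a$ is merely measurable and
uniformly elliptic and $b\in L_{d}$, one still has existence of solutions,
Aleksandrov's estimate, and Harnack's inequality
(\cite{Kr21a}, \cite{Kr21b}, \cite{Sa10}). Uniqueness cannot hold in this
generality: Nadirashvili \cite{Na97} and Safonov \cite{Sa99} showed that
for $d\geq3$ it can fail with $b=0$. What remains to be asked is whether
uniqueness depends on $a$ alone.

\smallskip
{\em Suppose that weak uniqueness holds for \eqref{sde} without the drift.
Does it hold for all $b\in L_{d}$? If not, for which $p$ does it hold for
all $b\in L_{p}$?}
\smallskip

Two partial answers are known. By Theorem 1.4 of \cite{Kr21a}, one can
take $p=d$ if the principal part satisfies suitable $W^{2}_{q}$-estimates
with $q$ slightly below $d$. For general $a$, Girsanov's theorem applies
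when $b\in L_{2d}$, since Aleksandrov's estimate then controls $|b|^{2}$
(cf.\ \cite{GM01}). The Fabes--Stroock exponent $d_{0}<d$ (\cite{FS84},
\cite{Kr21a}; see also \cite{CTW26}) lowers $2d$ to $2d_{0}$, but $d_{0}$
tends to $d$ as the ellipticity deteriorates. We know of no earlier result
deciding the question for any $p\in[d,2d)$.

We show that for $d\geq3$ the exact exponent is $2d-1$. In particular, the
answer to the first question is negative, even for drifts that are
subcritical with respect to scaling.

The positive part rests on an Aleksandrov type estimate for the product of
Green's function and the gradient of a solution. The weight is essential,
because the gradient itself admits no $L_{1}$-estimate, as Le, Sun, and
Tran \cite{LST26} recently proved.

The negative part shares with \cite{Na97} and \cite{Sa99} the idea of
passing a small difference up through many scales, but it does not use
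their examples. We make the diffusion perform a sequential statistical
test in the sense of Wald. To detect a bias of order $1/M$ in a small
ball, it runs a random walk on about $M$ copies of that ball for $M^{2}$
steps. A martingale can do this if the copies have radius about $M^{-2}$.
Hence each new scale multiplies the $L_{p}$-norm of the drift needed for a
visible effect by about
$$
M^{-1}\cdot M^{1/p}\cdot(M^{-2})^{d/p-1}=M^{(p-2d+1)/p}.
$$

The results are stated in Section \ref{s2}, and the positive ones are
proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} describes one
step of the test. In Section \ref{s6} we make elliptic diffusions imitate
finite Markov chains. The counterexamples are completed in Sections
\ref{s7} and \ref{s8}.

We close with notation. We write $x=(x^{1},x')$ with $x'\in\bR^{d-1}$,
denote the basis vectors by $e_{i}$, and call $e_{1}$ vertical. Set
$B_{R}=\{|x|<R\}$ and $\|f\|_{p}=\|f\|_{L_{p}(\bR^{d})}$. For
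$\delta\in(0,1)$, let $\bS_{\delta}$ be the set of symmetric matrices with
eigenvalues in $[\delta,\delta^{-1}]$. The space $C^{2}_{b}$ consists of
functions with bounded continuous derivatives up to order two. The letters
$N$ and $c$ denote positive constants that may change from line to line.

\section{Main results}\label{s2}

Let $a$ be a Borel $\bS_{\delta}$-valued function and $b$ a Borel vector
field on $\bR^{d}$, $d\geq2$. Denote by $\Pi_{x}(a,b)$ the set of laws of
all weak solutions of \eqref{sde}. We call the pair $(a,b)$ {\em well
posed\/} if $\Pi_{x}(a,b)$ has exactly one element for every $x$.

\begin{theorem}\label{t1}
Let $b\in L_{2d-1}+L_{\infty}$. Then $(a,b)$ is well posed if and only if
$(a,0)$ is well posed.
\end{theorem}

This covers $b\in L_{p}$ for all $p\geq2d-1$. The proof is in Section
\ref{s4}. The exponent cannot be lowered.

\begin{theorem}\label{t2}
Let $d\geq3$ and $d\leq p<2d-1$. There exist $\delta=\delta(d,p)$ and a
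compact set $\cC\subset B_{1}$ of measure zero such that, for any
$\varepsilon>0$, each of the following situations occurs:

(i) $(a,0)$ is well posed and $(a,b)$ is not;

(ii) $(a,b)$ is well posed and $(a,0)$ is not.

\noindent In both cases $a$ is $\bS_{\delta}$-valued,
$\|b\|_{p}\leq\varepsilon$, the coefficients are infinitely differentiable
outside $\cC$, and $(a,b)=(\Id,0)$ outside $B_{1}$.
\end{theorem}

The examples are built in Section \ref{s8}.

\begin{remark}
By H\"older's inequality the drift in (i) satisfies the Morrey condition
of \cite{Kr22} with as small a constant as we like. So the oscillation
assumption on $a$ made there cannot be replaced by weak uniqueness for the
principal part. Part (ii) contains a new proof of Nadirashvili's theorem.
We do not determine the critical exponent for a fixed $\delta$.
\end{remark}

Both theorems have quantitative forms, which concern smooth coefficients
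as well. For $\lambda>0$ and $f\in C_{0}^{\infty}$ set
$$
V_{b}f(x)=\sup_{P\in\Pi_{x}(a,b)}E\int_{0}^{\infty}e^{-\lambda t}f(x_{t})\,dt .
$$
For smooth bounded coefficients this is the bounded solution of
$\lambda u-Lu=f$.

\begin{theorem}\label{t3}
Let $b',b''\in L_{2d-1}$ and $\|b'\|_{d},\|b''\|_{d}\leq K$. Then
$$
\sup|V_{b'}f-V_{b''}f|\leq N(d,\delta,\lambda,K)\,\|b'-b''\|_{2d-1}\sup|f| .
$$
\end{theorem}

\begin{theorem}\label{t4}
Let $d\geq3$ and $1\leq p<2d-1$. There are $\kappa=\kappa(d)>0$ and
$\delta=\delta(d,p)$ with the following property. For any $\varepsilon>0$
there are a smooth $\bS_{\delta}$-valued $a$ and
$b\in C_{0}^{\infty}(B_{1})$ with $\|b\|_{p}\leq\varepsilon$ such that the
solutions of
$$
a^{ij}D_{ij}u=0,\qquad a^{ij}D_{ij}v+b^{i}D_{i}v=0\quad\text{in }B_{3}
$$
with boundary data $x^{1}x^{2}$ satisfy $v-u\geq\kappa$ on $\partial B_{2}$.
\end{theorem}

These two results are obtained in Sections \ref{s4} and \ref{s7}.

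To state the estimate behind the positive results, let $\cI(\delta,K)$ be
the class of It\^o processes $dx_{t}=\sqrt{2a_{t}}\,dw_{t}+b_{t}\,dt$ with
nonrandom $x_{0}$ such that $a_{t}\in\bS_{\delta}$ and
$|b_{t}|\leq\mathfrak b(x_{t})$, where $\|\mathfrak b\|_{d}\leq K$. Put
$$
L_{t}u=a_{t}^{ij}D_{ij}u(x_{t})+b^{i}_{t}D_{i}u(x_{t}),\qquad
\cE(\xi)=E\int_{0}^{\infty}e^{-\lambda t}\xi_{t}\,dt .
$$
Functions of $x$ appearing inside $\cE$ are evaluated at $x_{t}$.

\begin{theorem}\label{t5}
For any process in $\cI(\delta,K)$, $u\in C^{2}_{b}$, and Borel $f\geq0$,
$$
\cE(f|Du|)\leq N(d,\delta,\lambda,K)\,\|f\|_{2d-1}
\big(\sup|u|+\cE((L_{t}u)_{+})\big).
$$
\end{theorem}

The next section contains its proof.

\section{Auxiliary results and proof of Theorem \ref{t5}}\label{s3}

We use the following results of Krylov. They are Theorems 1.5 and 1.1 of
\cite{Kr21a} and Corollary 1.2 of \cite{Kr21b}, numbered as in the arXiv
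versions.

\begin{lemma}\label{known}
(i) There are $N,\nu>0$, depending only on $d,\delta,\lambda,K$, such that
for processes in $\cI(\delta,K)$ and Borel $f\geq0$
\begin{equation}\label{aleks}
\cE(f)\leq N\|e^{-\nu|\cdot-x_{0}|}f\|_{d}.
\end{equation}
The laws of these processes with a given starting point form a tight set.

(ii) If $b\in L_{d}$, then $\Pi_{x}(a,b)\neq\emptyset$. If $a_{n}$ are
$\bS_{\delta}$-valued, $a_{n}\to a$ (a.e.), and $b_{n}\to b$ in $L_{d}$,
then any weak limit point of $P_{n}\in\Pi_{x}(a_{n},b_{n})$ belongs to
$\Pi_{x}(a,b)$.
\end{lemma}

We also need a form of Krylov's estimate for degenerate processes
(cf.\ \cite{Kr86}).

\begin{lemma}\label{degenerate}
Let $y_{t}$ be an It\^o process in $\bR^{d}$ with drift $\beta_{t}$ and
$d\langle y\rangle_{t}=2\alpha_{t}\,dt$, where $\alpha_{t}$ is bounded.
Then for Borel $f\geq0$
$$
\cE\big((\det\alpha_{t})^{1/d}f(y_{t})\big)\leq
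N(d)\,\|f\|_{d}\,\cE\big(\lambda|y_{t}-y_{0}|+|\beta_{t}|\big).
$$
\end{lemma}

\begin{proof}
It suffices to consider continuous $f$ with compact support and, by
scaling, we may assume that the support lies in $B_{1}$. Theorem 2.3 of
\cite{Kr21b} provides a convex function $z$ on $B_{4}$ with
$|z|\leq N\|f\|_{d}$ whose mollifications satisfy
$\alpha^{ij}D_{ij}z^{(\varepsilon)}\geq(\det\alpha)^{1/d}f^{(\varepsilon)}$
in $B_{2}$ for all $\alpha\geq0$. Extend $z$ from $B_{3}$ to a convex
function on $\bR^{d}$ with $|Dz|\leq N\|f\|_{d}$. For $\varepsilon<1$ the
inequality then holds everywhere. Apply It\^o's formula to
$e^{-\lambda t}(z^{(\varepsilon)}(y_{t})-z^{(\varepsilon)}(y_{0}))$ and
let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
Normalize $u$ so that $\sup|u|+\cE((L_{t}u)_{+})=1$. It\^o's formula gives
$\cE(L_{t}u)=\lambda\cE(u)-u(x_{0})$, so $\cE(|L_{t}u|)\leq2$. Applied to
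$u^{2}$ it gives
\begin{equation}\label{energy}
2\delta\,\cE(|Du|^{2})\leq\cE(L_{t}(u^{2}))-2\cE(uL_{t}u)\leq5 .
\end{equation}

Next we use $u$ as one of the coordinates. Let
$\Phi=(u,x^{2},\dots,x^{d})$ and $J=|\det D\Phi|=|D_{1}u|$. For
$y_{t}=\Phi(x_{t})$ we have $\det\alpha_{t}\geq\delta^{d}J^{2}(x_{t})$ and
$|\beta_{t}|\leq|L_{t}u|+|b_{t}|$. By \eqref{aleks},
$\cE(|b_{t}|+|x_{t}-x_{0}|)\leq N$. Hence Lemma \ref{degenerate} yields
$$
\cE\big(J^{2/d}F(\Phi)\big)\leq N\|F\|_{d}
$$
for Borel $F\geq0$. Given a Borel $\varphi\geq0$, define $F$ by
$$
F^{d}(y)=\sum_{x:\ \Phi(x)=y,\ J(x)>0}\varphi^{d}(x)/J(x).
$$
This function is Borel, since $\Phi$ is a local diffeomorphism on
$\{J>0\}$. The area formula gives $\|F\|_{d}\leq\|\varphi\|_{d}$, and
clearly $J^{2/d}F(\Phi)\geq J^{1/d}\varphi$. Repeating the argument for
the other coordinates, we obtain
\begin{equation}\label{lifted}
\cE(\varphi|Du|^{1/d})\leq N\|\varphi\|_{d}.
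\end{equation}
Finally, take $\varphi=f^{(2d-1)/d}$. Then
$$
f|Du|=\big(\varphi|Du|^{1/d}\big)^{d/(2d-1)}\big(|Du|^{2}\big)^{(d-1)/(2d-1)},
$$
and the result follows from H\"older's inequality, \eqref{energy}, and
\eqref{lifted}.
\end{proof}

\section{Proof of Theorems \ref{t3} and \ref{t1}}\label{s4}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $x$ and assume that $|f|\leq1$. Let $\|b\|_{d}\leq K$, let
$\beta\in C_{0}^{\infty}$ be a vector field, and put
$\varepsilon=\|b-\beta\|_{2d-1}$. We will show that
\begin{equation}\label{near}
|V_{b}f(x)-V_{\beta}f(x)|\leq N\varepsilon\quad\text{if }
\varepsilon\leq\varepsilon_{0},
\end{equation}
where $N$ and $\varepsilon_{0}>0$ depend only on $d,\delta,\lambda,K$.
Letting $\beta\to b''$ in $L_{2d-1}$ then proves the theorem when
$\|b'-b''\|_{2d-1}<\varepsilon_{0}$. In the remaining case it follows from
$|V_{b}f|\leq1/\lambda$.

By \eqref{aleks} there are mollifications $a_{n}$ of $a$ such that
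$\cE(|a-a_{n}|^{2})\leq n^{-2}$ for all processes in
$\cI(\delta,K+\|\beta\|_{d})$ starting at $x$. Consider the Bellman
equation
$$
\max_{\alpha\in\bS_{\delta}}\big[\alpha^{ij}D_{ij}v-n|\alpha-a_{n}|^{2}\big]
+\beta^{i}D_{i}v-\lambda v+f=0\quad\text{in }\bR^{d},
$$
where $|\cdot|$ is the Hilbert--Schmidt norm. By the Evans--Krylov theory
it has a solution $v_{n}\in C^{2}_{b}$ with $\lambda|v_{n}|\leq1$ (solve
in large balls and use interior estimates; see Chapter 17 of \cite{GT}).
Let $\alpha_{n}$ be the maximizer. It is the projection of
$a_{n}+D^{2}v_{n}/(2n)$ onto $\bS_{\delta}$ and hence is continuous.

Take $P\in\Pi_{x}(a,b)$ and set $I=\cE(|b-\beta|\,|Dv_{n}|)$, which is
finite. We have
$$
Lv_{n}\leq\lambda v_{n}-f+n|a-a_{n}|^{2}+|b-\beta|\,|Dv_{n}| .
$$
Theorem \ref{t5} gives $I\leq N\varepsilon(1+I)$. So $I\leq N\varepsilon$
if $\varepsilon_{0}$ is small. By It\^o's formula,
\begin{equation}\label{upper}
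V_{b}f(x)\leq v_{n}(x)+1/n+N\varepsilon .
\end{equation}

Now take $P_{n}\in\Pi_{x}(\alpha_{n},b)$ and write $\cE_{n}$ for the
corresponding functional. We have
$$
\alpha_{n}^{ij}D_{ij}v_{n}+b^{i}D_{i}v_{n}
=\lambda v_{n}-f+n|\alpha_{n}-a_{n}|^{2}+(b-\beta)^{i}D_{i}v_{n}.
$$
Theorem \ref{t5}, applied to $-v_{n}$, shows as before that
$\cE_{n}(|b-\beta|\,|Dv_{n}|)\leq N\varepsilon$. Therefore
\begin{equation}\label{lower}
v_{n}(x)+n\,\cE_{n}(|\alpha_{n}-a_{n}|^{2})\leq\cE_{n}(f)+N\varepsilon .
\end{equation}
In particular, $\cE_{n}(|\alpha_{n}-a|)\to0$. So for
$\phi\in C_{0}^{\infty}$ the process
$\phi(x_{t})-\int_{0}^{t}L\phi(x_{s})\,ds$ differs from a
$P_{n}$-martingale by a term tending to zero in the mean. Estimate
\eqref{aleks} holds uniformly for the tight sequence $P_{n}$ and for its
limit points, and it allows us to approximate $L\phi$ in $L_{d}$ by
bounded continuous functions. Thus every limit point solves the martingale
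problem for $L$, that is, belongs to $\Pi_{x}(a,b)$. From \eqref{lower} we
get
$$
\limsup_{n\to\infty}v_{n}(x)\leq V_{b}f(x)+N\varepsilon .
$$
This inequality and \eqref{upper}, used with $\beta$ in place of $b$, show
that $v_{n}(x)\to V_{\beta}f(x)$. Used with $b$, they then give
\eqref{near}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Girsanov's theorem, adding a bounded drift does not affect
well-posedness. Replacing $b$ with $bI_{|b|>k}$ for a large $k$, we may
assume that $b\in L_{d}\cap L_{2d-1}$.

Uniqueness of one-dimensional distributions for all starting points
implies uniqueness of laws (Section 6.2 of \cite{SV}). Hence $(a,b)$ is
well posed if and only if $V_{b}f=-V_{b}(-f)$ for all $\lambda$ and $f$.
By Theorem \ref{t3}, the set of such $b$ is closed in
$L_{d}\cap L_{2d-1}$. It is also invariant under translations by the dense
subspace of bounded elements. So it is either empty or the whole space.
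\end{proof}

\section{Testing a perturbation of the Laplacian}\label{s5}

From now on $d\geq3$ and $g(x)=x^{1}x^{2}$. Note that $a^{ij}D_{ij}g=0$
whenever $a$ is diagonal.

\begin{definition}
A {\em device\/} is a smooth function $a$ with values in the symmetric
positive definite matrices which equals $\Id$ outside a compact subset of
$B_{1}$. We denote by $u_{a}$ the solution of $a^{ij}D_{ij}u=0$ in $B_{3}$
with $u=g$ on $\partial B_{3}$.
\end{definition}

Let $\psi(x)=z+\ell x$, and suppose that a diffusion matrix equals $\Id$
in $\psi(B_{4})$. To {\em insert $a$ at $\psi$} means to replace this
matrix with $a\circ\psi^{-1}$ in $\psi(B_{1})$. A {\em crossing\/} at
$\psi$ is a piece of the path from a hitting time of $\psi(\bar B_{2})$ to
the next exit from $\psi(B_{3})$. The following crossing begins at the
next hit of $\psi(\bar B_{2})$. The function $g\circ\psi-\ell^{2}g$ is
affine. So, in the absence of drift, the mean increment of $g$ over a
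crossing that starts at $\psi(y)$ equals
\begin{equation}\label{increment}
\ell^{2}(u_{a}-g)(y).
\end{equation}

Let $Q=[-1,1]^{d}$, call $Q\cap\{|x^{1}|<1/2\}$ the {\em slab}, and put
$$
a_{Q}(x)=\diag\big(I_{|x^{1}|<1},\ I_{|x^{1}|>1/2,\,|x^{2}|<1},\ \dots,\
I_{|x^{1}|>1/2,\,|x^{d}|<1}\big).
$$
The corresponding process is explicit. Its first coordinate is a Brownian
motion. The others are independent Brownian motions run with the clock
$\int_{0}^{t}I_{|x^{1}_{s}|>1/2}\,ds$. Each coordinate is stopped at
$\pm1$, so the process ends at a vertex of $Q$. In the slab it moves
vertically, and in $Q^{+}=(1/2,1)\times(-1,1)^{d-1}$ we have $a_{Q}=\Id$.

Let $\mu\in(0,1/20]$ and insert a device $a$ at
$\psi_{Q}(x)=\frac34e_{1}+\mu x$. For $|\theta|\leq1/2$, start the
resulting process at
$$
y(\theta)=(-\theta,1/2,0,\dots,0).
$$
We call this process the {\em test\/} of $a$. At its terminal vertex
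$g=\pm1$, and we denote the mean of this value by $m(a,\theta)$.

\begin{lemma}\label{test}
One can fix $\mu=\mu(d)$ so that the following holds for all devices.

(i) The number of crossings in a test has a geometric tail with constants
depending only on $d$.

(ii) We have $m(a,\theta)=\gamma(a)(\theta^{*}(a)-\theta)$, where
$1/4\leq\gamma(a)\leq1$ and $|\theta^{*}(a)|\leq1/8$.

(iii) If $\pm(u_{a}-g)\geq\kappa>0$ on $\partial B_{2}$, then
$\pm\theta^{*}(a)\geq c(d)\kappa$.

(iv) If devices $a_{s}(x)$ are smooth in $(s,x)$, then $\theta^{*}(a_{s})$
is continuous in $s$.
\end{lemma}

\begin{proof}
Since $d\geq3$, a Brownian motion started on $\psi_{Q}(\partial B_{3})$
leaves $Q^{+}$ through the face $x^{1}=1$ before hitting
$\psi_{Q}(\bar B_{2})$ with probability at least $c(d)$, whatever $\mu$
is. After that there are no more crossings. This proves (i).

Between crossings $g(x_{t})$ is a martingale. Also $|u_{a}-g|\leq7$ on
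$\partial B_{2}$. By \eqref{increment} and (i),
$|m(a,\theta)+\theta/2|\leq N\mu^{2}$, and we choose $\mu$ to make this at
most $1/16$. The motion is vertical until the slab is first left, so
$m(a,\theta)$ is affine in $\theta$. This gives (ii). Assertion (iii)
follows from \eqref{increment} with $\theta=0$, because the probability of
at least one crossing is positive and independent of $a$.

By interior estimates and the maximum principle, the law of the endpoint
of a crossing is continuous in $s$ in total variation, uniformly in the
starting point. Together with (i) this proves (iv).
\end{proof}

\section{Diffusions imitating Markov chains}\label{s6}

An {\em automaton\/} consists of states $1,\dots,n$, one of which, $j_{0}$,
is initial. Some states are {\em final\/} and carry a sign. Every other
state $j$ is {\em ordinary\/} and has two successors $j^{+},j^{-}$ with
$|j^{\pm}-j|\leq2$. Given numbers $m_{j}\in[-1,1]$, the associated chain
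starts at $j_{0}$, moves from $j$ to $j^{\pm}$ with probability
$(1\pm m_{j})/2$, and stops at final states.

With $\kappa$ from the next theorem, we call a device {\em positive\/} if
$u_{a}-g\geq\kappa$ on $\partial B_{2}$ and {\em negative\/} if
$u_{a}-g\leq-\kappa$ there.

\begin{theorem}\label{machine}
There are $\kappa,c_{0}\in(0,1)$, depending only on $d$, with the
following property. Take an automaton, an integer $T\geq n$,
$|\theta|\leq1/8$, and $\eta>0$, and set $r=c_{0}/T$. Then there are a
device $A$ and, for ordinary $j$, maps $\psi_{j}(x)=z_{j}+\mu rx$ such
that the balls $\psi_{j}(\bar B_{4})$ are disjoint, lie in $B_{1}$, and
$A=\Id$ on them. Moreover, insert arbitrary devices $a_{j}$ at $\psi_{j}$,
call the result $a$, and consider the chain with $m_{j}=m(a_{j},\theta)$.
Then:

(i) If with probability at least $1-c_{0}$ the chain reaches a positive
(negative) final state within $T$ steps, then $a$ is positive (negative).

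(ii) Let $J$ be a set of ordinary states. The diffusion $(a,0)$ started on
$\partial B_{2}$ hits $\bigcup_{j\in J}\psi_{j}(\bar B_{2})$ before
leaving $B_{3}$ with probability at most
$2P(\text{the chain visits }J)+\eta$.
\end{theorem}

It is important that $A$ does not depend on the $a_{j}$, not even on their
ellipticity. We first build a degenerate process with these properties and
then approximate it.

\begin{proof}
{\em Step 1. The cells.} Let $h=h(d)$ be small, as specified below, and
let $c_{0}=h/100$. Then $nr\leq h/100$. For each state put
$y_{j}=4jre_{3}+ry(\theta)$. We use three kinds of closed sets, called
{\em cells}.

The {\em cubes\/} are $Q_{j}=4jre_{3}+rQ$ for ordinary $j$. We put
$\psi_{j}=4jre_{3}+r\psi_{Q}$.

The {\em lids\/} are the two horizontal faces of the box
$H=[-2h,2h]\times[-h,h]^{d-1}$. All cubes lie inside $H$.

The {\em wires\/} are the following segments. For each state, $S_{j}$
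starts at $y_{j}$ and has direction $e_{2}$. For a final state with sign
$\pm$, let
$$
F_{j}=\{y_{j}+s(e_{1}\pm e_{2}+e_{3}):|s|\leq1/4\}.
$$
To each vertex $v$ of a cube or a lid assign a state $k$: if $v\in Q_{j}$
and $\pm g(v)>0$, then $k=j^{\pm}$, and if $v$ is on a lid, then
$k=j_{0}$. Choose distinct points $q_{v}\in S_{k}$ with second coordinate
close to $20|v^{2}|$, and points $p_{v}$ close to
$v+5(-v^{1},v^{2},0,\dots,0)$. Here ``close'' means within $|v^{2}|/100$.
The wire $W_{v}$ starts at $p_{v}$ and passes through $v$. The wire
$W'_{v}$ starts at $q_{v}$ and passes through $p_{v}$.

The wires $S_{j},W_{v},W_{v}'$ have length $1/8$. Their other ends, and
both ends of each $F_{j}$, are called {\em far ends}. In the sequence
$$
\text{cube or lid}\ \to\ W_{v}\ \to\ W'_{v}\ \to\ S_{k}\ \to\ Q_{k}\text{ or }F_{k}
$$
each cell is called a {\em predecessor\/} of the next one.

For small $h$, suitable $p_{v}$, and after slightly moving the far ends
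along their wires, the following holds.

(a) All cells lie in $B_{1/2}$. The points $v,p_{v},q_{v},y_{k}$ are
within $N(d)|v^{2}|$ of each other. At far ends $|x'|\geq c(d)$.

(b) Two cells meet only if one is a predecessor of the other. They then
meet only at $v$, $p_{v}$, $q_{v}$, or $y_{k}$, except that $S_{k}$ runs
through the slab of $Q_{k}$. The line of $W_{v}$ meets the box ($Q_{j}$ or
$H$) with vertex $v$ only at $v$.

(c) The vertical line through a far end meets no other cell.

Property (a) is immediate from the formulas. To check (b), project onto
the $(x^{1},x^{2})$-plane and let
$R_{v}=\{|x^{1}|\leq|v^{1}|,\ |x^{2}|\leq|v^{2}|\}$. The projected line of
$W_{v}$ touches $R_{v}$ only at a corner. The projected line of $W'_{v}$
passes close to $(-4v^{1},6v^{2})$ and $(-\theta r,20|v^{2}|)$. On it
$|x^{1}|>2|v^{1}|$ whenever $|x^{2}|\leq|v^{2}|$, so it misses $R_{v}$.
Hence these wires have no unwanted intersections with the cubes, nor with
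the lids if $v$ is on a lid. All remaining wires satisfy $|x^{1}|<2h$
where $|x^{2}|\leq h$, so they miss the lids. The $S_{j}$ and $F_{j}$ have
no unwanted intersections with each other or with the cubes, as one sees
by comparing $x^{1}$ and $x^{3}$.

Now choose the $p_{v}$ one at a time. We require the two new lines to
avoid all other points $v',q_{v'}$ and all lines already drawn, apart from
the intersection at $q_{v}$. We also require that no two wires lie in one
vertical $2$-plane. These conditions exclude finitely many $2$-planes,
which is harmless as $d\geq3$. This gives (b). The horizontal projections
of two wires now have at most one common point, so (c) is achieved by
moving the far ends.

\smallskip
{\em Step 2. The ideal process.} Take a smooth $\chi$ with
$0\leq\chi\leq1$ which vanishes exactly on $\bar B_{1/2}$ and equals $1$
outside $B_{3/4}$. Set $a^{\circ}=\diag(1,\chi^{2},\dots,\chi^{2})$. The
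{\em ideal process\/} consists of stages of the following types.

\begin{enumerate}
\item From $\partial B_{2}$ or $\partial B_{1/2}$, run the diffusion
$(a^{\circ},0)$ until it hits a lid or $\partial B_{3}$. On
$\partial B_{3}$ the process ends; call this time $\tau$.
\item On a lid, run independent horizontal Brownian motions, each stopped
at $\pm h$, until a vertex is reached.
\item From $v$, $p_{v}$, $q_{v}$, or $y_{j}$ with $j$ final, run a
Brownian motion along the next wire until one of its ends.
\item From a far end, run a vertical Brownian motion until
$\partial B_{1/2}$. From $y_{j}$ with $j$ ordinary, do the same until the
slab of $Q_{j}$ is left.
\item In $Q_{j}$, continue the rescaled test until a vertex or
$\psi_{j}(\bar B_{2})$ is hit.
\item From $\psi_{j}(\partial B_{2})$, perform a crossing with $a_{j}$
inserted.
\end{enumerate}
We write $P^{\circ},E^{\circ}$ for this process. By (a), a passage from a
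lid to $y_{j_{0}}$ is interrupted at a far end with probability at most
$Nh$. For a passage from a vertex of a cube to the next $y_{k}$, this
probability is between $cr$ and $Nr$. Until an interruption, the states
visited follow the chain.

In a stage of type (1), $x'_{t}$ is a time-changed Brownian motion in
$\bR^{d-1}$, so $\ln|x'_{t}|$ is a local submartingale. Hence, after a far
end, the process returns to a lid with probability at most
$N/|\ln h|\leq1/2$. It follows that the expected number of stages of type
(2) is at most $2$. If $\Lambda_{J}$ is the event that a test is started
in some $Q_{j}$ with $j\in J$, then
\begin{equation}\label{ideal2}
P_{x}^{\circ}(\Lambda_{J})\leq2P(\text{the chain visits }J),\qquad|x|=2 .
\end{equation}
With Lemma \ref{test} (i) it also follows that the expected total number
of stages is bounded independently of the devices $a_{j}$.

Suppose that the hypothesis of (i) holds with the positive sign, and let
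$U(x)=E_{x}^{\circ}g(x_{\tau})$. In stages of types (1) and (4) the
process $g(x_{t})$ is a martingale. At the ends of a positive $F_{j}$ we
have $g\geq1/20$, so $U\geq1/20-N/|\ln h|$ there. From a lid, the first
far end reached is such an end with probability at least
$1-c_{0}-Nh-NrT\geq1-Nh$. We can therefore fix $h=h(d)$ so that
$U-g\geq1/40$ on the lids. By the support theorem, a stage of type (1)
from $\partial B_{2}$ ends on a lid with probability at least
$p_{0}=p_{0}(d)>0$. With $\kappa=p_{0}/80$ we obtain
\begin{equation}\label{ideal1}
E_{x}^{\circ}g(x_{\tau})-g(x)\geq2\kappa,\qquad|x|=2 .
\end{equation}
The negative case is symmetric.

We need two more properties of the ideal process.

First, {\em almost surely a stage of type (1) touches no wire, no cube,
and no edge of a lid}. In $B_{1/2}$ the motion is vertical, so the lids
shield the cubes. The wires and the relative boundaries of the lids lie in
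$\Gamma=B_{1/2}\cap(\bR\times Z)$ for a closed null set
$Z\subset\bR^{d-1}$. A path that visits $\Gamma$ stays there for an
interval of time. The diffusion $(a^{\circ},0)$ is given by a stochastic
flow of diffeomorphisms, so the probability $q(x)$ of visiting $\Gamma$
vanishes for almost all $x$. In $\{|x|>1/2\}$ the operator is elliptic, so
$q$ is continuous there and thus zero. From $\partial B_{1/2}$ the path
enters $\{|x|>1/2\}$ at arbitrarily small times, since otherwise the
Brownian motion $x^{1}_{t}$ would stay on one side of its starting point.
Hence $q=0$ on $\partial B_{1/2}$ too.

Second, {\em almost surely a stage of type (5) does not touch $S_{j}$}.
Such a stage starts outside the slab, so the clock of the horizontal
coordinates is positive at all positive times. Hence $x^{3}_{t}\neq4jr$
for all rational $t>0$. Touching $S_{j}$ would force $x_{t}^{3}=4jr$ on an
interval of time.

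\smallskip
{\em Step 3. Coefficients for the ideal process.} For a cell $C$, let
$V_{C}$ be the set of its vertices (ends, for a wire). For small $\rho>0$
put
$$
U_{C}=\{x:\dist(x,C)<\rho\dist(x,V_{C})\}.
$$
This is an open neighborhood of $C\setminus V_{C}$. For small $\rho$ these
sets overlap only near the intersections listed in (b). Define $a^{\rho}$
in $U_{C}$ as follows.

\begin{itemize}
\item For a wire, $a^{\rho}$ is the orthogonal projection $P_{C}$ onto its
direction.
\item For a cube, $a^{\rho}(x)=a_{Q}((x-4jre_{3})/r)$.
\item For a lid, $a^{\rho}=\diag(0,I_{|x^{2}|<h},\dots,I_{|x^{d}|<h})$ if
$|x^{1}|<2h$, and $a^{\rho}=e_{1}\otimes e_{1}$ otherwise.
\end{itemize}
On overlaps the rule of the predecessor is used. Elsewhere
$a^{\rho}=a^{\circ}$. The function $a^{\rho}$ is bounded and its trace is
at least $1$.

Call a continuous martingale {\em admissible\/} if
$d\langle x\rangle_{t}=2\alpha_{t}\,dt$, where for almost all $t$ the
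matrix $\alpha_{t}$ lies in the closed convex hull of the values of
$a^{\rho}$ on every neighborhood of $x_{t}$. A stage of the ideal process
is said to {\em fail\/} in two cases: it is of type (1) and meets the
closure of $\{a^{\rho}\neq a^{\circ}\}$ before its end, or it is of type
(5) and meets $\bar U_{S_{j}}$.

We claim that {\em an admissible martingale issued from the starting point
of a stage of type (1)--(5) has the law of that stage until the stage ends
or fails.}

For type (1) this is uniqueness for equations with Lipschitz coefficients.
For the other types we use an elementary fact. Let $\xi_{t}$ be a
continuous local martingale with $\xi_{0}\geq0$. Then
\begin{equation}\label{absorb}
\int I_{\xi_{t}<0}\,d\langle\xi\rangle_{t}=0\quad\Longrightarrow\quad
\xi\geq0\text{ and $\xi$ is absorbed at }0 .
\end{equation}
Indeed, by It\^o's formula $(\xi_{-})^{3}$ is a nonnegative local
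martingale starting at zero, and nonnegative local martingales are
absorbed at zero.

For types (2) and (5), apply \eqref{absorb} to the signed distances to the
faces. The martingale stays in the lid or the cube, and each coordinate is
absorbed at its extreme values. The matrices $\alpha_{t}$ are diagonal,
and their entries for the unabsorbed coordinates are as prescribed. For a
cube we use here that no time is spent on the two planes bounding the
slab. For a lid we use that $x^{1}_{t}$ is constant, so that
$e_{1}\otimes e_{1}$ has weight zero in $\alpha_{t}$.

For types (3) and (4), let $W$ be the wire or the vertical segment to be
followed. Near the relative interior of $W$ we have $a^{\rho}=P_{W}$,
except near finitely many points $z$ at which a cell $C$ ends on $W$. At
such a point there is an affine function $\phi$ which vanishes on $W$ and
is positive on $C\setminus\{z\}$. If $C$ is a cube or a lid, (b) allows us
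to take $\phi$ positive on the whole box minus $z$, so that
$D_{i}\phi\neq0$ for all $i$. For small $\rho$ we have $\phi>0$ on
$\bar U_{C}\setminus\{z\}$. Near $z$ we have $a^{\rho}=P_{W}$ outside
$U_{C}$, and the finitely many values $\alpha$ taken in $U_{C}$ satisfy
$\alpha^{ij}D_{i}\phi D_{j}\phi>0$. By \eqref{absorb}, $\phi(x_{t})$
remains zero while $x_{t}$ is near $z$. Its quadratic variation vanishes,
which forces $\alpha_{t}=P_{W}$. The claim follows.

As $\rho\downarrow0$, the probability that a stage with a given starting
point fails tends to zero. This follows from the last two properties in
Step 2 and the fact that a lid changes $a^{\circ}$ only on its inner side.
The relevant starting points form a finite set together with the spheres
$\partial B_{2}$ and $\psi_{j}(\partial B_{3})$. On these spheres the
convergence is uniform by Harnack's inequality for harmonic functions. The
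expected number of stages is bounded. So, given $\eta'>0$, we can fix
$\rho$ such that, for all devices and $|x|=2$,
\begin{equation}\label{fail}
P^{\circ}_{x}(\text{some stage fails})\leq\eta'/20 .
\end{equation}

\smallskip
{\em Step 4. Smoothing.} Let
$A^{\varepsilon}=(1-\varepsilon)(a^{\rho})^{(\varepsilon)}+\varepsilon\Id$,
where $(a^{\rho})^{(\varepsilon)}$ is a mollification at scale
$\varepsilon$. For small $\varepsilon$ this is a device equal to $\Id$ on
the balls $\psi_{j}(\bar B_{4})$. We claim that the following holds for
all sufficiently small $\varepsilon$, uniformly in the inserted devices.
Let $\varphi\in\{g,-g,0\}$ and let $J$ be a set of ordinary states. Let
$u\in C(\bar B_{3})$ satisfy $|u|\leq5$, $u=\varphi$ on $\partial B_{3}$,
and $a^{ij}D_{ij}u=0$ in $B_{3}\setminus\bigcup_{J}\psi_{j}(\bar B_{2})$.
Then
\begin{equation}\label{approx}
u(x)\geq E_{x}^{\circ}\big[\varphi(x_{\tau})I_{\Lambda_{J}^{c}}\big]
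-5P_{x}^{\circ}(\Lambda_{J})-\eta',\qquad|x|=2 .
\end{equation}

Suppose not. Then there are $\varepsilon_{k}\downarrow0$, devices
$a_{j}^{k}$, functions $u_{k}$, and points $x_{k}$ violating
\eqref{approx}, with the same $\varphi$ and $J$. The $u_{k}$ are harmonic
in $B_{3}\setminus\bar B_{1}$ and in $\psi_{j}(B_{4}\setminus\bar B_{1})$
for $j\notin J$. We may assume that they converge locally uniformly there,
and up to $\partial B_{3}$. Following \cite{BP87}, introduce the lower
semicontinuous function
$$
\underline u(x)=\liminf_{k\to\infty,\ y\to x}u_{k}(y).
$$

Let $F$ be a closed set containing $B_{3}^{c}$ and all
$\psi_{j}(\bar B_{2})$, let $\gamma$ be its hitting time, and let
$x\notin F$. We show that some admissible martingale issued from $x$
satisfies
\begin{equation}\label{super}
\underline u(x)\geq E\underline u(x_{\gamma}).
\end{equation}
Along a subsequence, choose $y_{k}\to x$ with
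$u_{k}(y_{k})\to\underline u(x)$, in such a way that the diffusions
$(A^{\varepsilon_{k}},0)$ issued from $y_{k}$ converge in law. The limit
is admissible, because up to $O(\varepsilon_{k})$ their diffusion matrices
are averages of nearby values of $a^{\rho}$. Let $\gamma_{s}$ be the
minimum of $1/s$ and the hitting time of the closed $s$-neighborhood of
$F$. For all but countably many $s$, it is an almost surely continuous
functional of the limit path. By It\^o's formula,
$u_{k}(y_{k})=E_{k}u_{k}(x_{\gamma_{s}})$. Skorokhod's representation and
Fatou's lemma give $\underline u(x)\geq E\underline u(x_{\gamma_{s}})$.
Letting $s\downarrow0$ and using lower semicontinuity, we get
\eqref{super}.

By Step 3 and \eqref{super}, the mean of $\underline u$ does not increase
over any stage of type (1)--(5), stopped at failure. Over a crossing at
$\psi_{j}$, $j\notin J$, with $a_{j}^{k}$ inserted, the mean of $u_{k}$ is
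preserved. Hence the mean of $\underline u$ changes by $o(1)$, uniformly
in the starting point. Sum these inequalities along the ideal process with
devices $a_{j}^{k}$, until $\tau$, a failure, or the start of a test in
some $Q_{j}$, $j\in J$. By \eqref{fail} and the bound on the number of
stages,
$$
\underline u(x_{k})\geq E_{x_{k}}^{\circ}\big[\varphi(x_{\tau})I_{\Lambda_{J}^{c}}\big]
-5P_{x_{k}}^{\circ}(\Lambda_{J})-\eta'/2-o(1).
$$
Since $u_{k}(x_{k})-\underline u(x_{k})\to0$, this is a contradiction.

Take $\eta'=\min(\eta,\kappa)$ and $A=A^{\varepsilon}$ with $\varepsilon$
small. Assertion (i) follows from \eqref{ideal1} and \eqref{approx} with
$J=\emptyset$ and $u=\pm u_{a}$. Assertion (ii) follows from
\eqref{ideal2} and \eqref{approx} with $u$ equal to $-5$ times the hitting
probability.
\end{proof}

\section{Proof of Theorem \ref{t4}}\label{s7}

By Lemma \ref{test} there is $\kappa_{1}=\kappa_{1}(d)\in(0,1/8]$ such
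that $\theta^{*}\geq\kappa_{1}$ for positive devices and
$\theta^{*}\leq-\kappa_{1}$ for negative ones.

Recall the gambler's ruin estimates. Let a walk with steps $\pm1$ of mean
$m>0$ start at $0$ and stop at $\pm M$. Then
\begin{equation}\label{ruin}
P(\text{it ends at }-M)\leq e^{-2mM},\qquad
P(\text{it makes more than $M^{2}$ steps})\leq\frac1{mM}.
\end{equation}
The second bound holds because the mean duration is at most $M/m$.

View this walk as an automaton whose final states $\pm M$ have signs
$\pm$. Apply Theorem \ref{machine} with $T=M^{2}$, $M\geq3$, and $\eta=1$,
and insert the same device $a$ at all $2M-1$ places. Call the result
$R_{M,\theta}a$. Put $\omega_{M}=8/(c_{0}M)$. Lemma \ref{test} (ii) and
\eqref{ruin} show that
\begin{equation}\label{amplify}
\begin{aligned}
\theta^{*}(a)\geq\theta+\omega_{M}\quad&\Longrightarrow\quad
R_{M,\theta}a\text{ is positive},\\
\theta^{*}(a)\leq\theta-\omega_{M}\quad&\Longrightarrow\quad
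R_{M,\theta}a\text{ is negative}.
\end{aligned}
\end{equation}

The drift is introduced by a change of variables, as in Zvonkin's method
\cite{Zv74}.

\begin{definition}
Let $a,a'$ be devices. The pair $(a,b)$ is {\em equivalent\/} to $a'$ if
there is a smooth diffeomorphism $\Psi$, equal to the identity outside a
compact subset of $B_{1}$, such that for all smooth $u$
$$
(a^{ij}D_{ij}+b^{i}D_{i})(u\circ\Psi)=(a'^{ij}D_{ij}u)\circ\Psi .
$$
A family of devices $a_{s}$, $s\in[0,1]$, smooth in $(s,x)$, has {\em
cost\/} at most $C$ if for all $s,s'$ there is $b$ with
$\|b\|_{p}\leq C|s-s'|$ such that $(a_{s},b)$ is equivalent to $a_{s'}$.
\end{definition}

\begin{lemma}\label{seed}
There is a family of finite cost with
$\theta^{*}(a_{0})<\theta^{*}(a_{1})$.
\end{lemma}

\begin{proof}
For $\varphi\in C_{0}^{\infty}(B_{1})$ and small $s$ put
$$
\Phi_{s}(x)=x+s\varphi(x)e_{1},\qquad
a_{s}=(D\Phi_{s}D\Phi_{s}^{*})\circ\Phi_{s}^{-1}.
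$$
Let $\Psi=\Phi_{s'}\circ\Phi_{s}^{-1}$ and
$b=-(D\Psi)^{-1}a_{s}^{ij}D_{ij}\Psi$. Then $(a_{s},b)$ is equivalent to
$a_{s'}$ and $|b|\leq N|s-s'|I_{B_{1}}$. Since $a_{0}=\Id$, we have
$m(a_{0},0)=0$. After an affine change of the parameter, it therefore
suffices to have $m(a_{s},0)\neq0$ for some small $s$.

We have $a_{s}^{12}=s(D_{2}\varphi)\circ\Phi_{s}^{-1}$. It\^o's formula
and the decomposition into crossings give
$$
\lim_{s\to0}s^{-1}m(a_{s},0)=2\int G\cdot(D_{2}\varphi)\circ\psi_{Q}^{-1}\,dx,
$$
where $G$ is the occupation density in $Q^{+}$ of the test of $\Id$. The
function $G$ is positive and harmonic. If the limit vanished for all
$\varphi$, then $D_{2}G=0$ in $Q^{+}$ by analyticity. The mean time spent
in $Q^{+}\cap\{x^{2}>1-t\}$ would then equal $ct$ with $c>0$. But It\^o's
formula for $(x^{2}-1+t)_{+}^{2}$ bounds this time by $t^{2}/2$ for small
$t$.
\end{proof}

\begin{lemma}\label{switch}
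Let $1\leq p<2d-1$. There is $\delta=\delta(d,p)$ such that for every
$\varepsilon>0$ there is an $\bS_{\delta}$-valued family of cost at most
$\varepsilon$ with $a_{0}$ negative and $a_{1}$ positive.
\end{lemma}

\begin{proof}
Apply $R_{M',\theta}$ to the family from Lemma \ref{seed}, with $\theta$
midway between $\theta^{*}(a_{0})$ and $\theta^{*}(a_{1})$ and $M'$ large.
By \eqref{amplify} we get a family of finite cost going from a negative to
a positive device.

Now let $a_{s}$ be any such family, of cost at most $C$. For large $M$ put
$k=\lfloor\kappa_{1}/\omega_{M}\rfloor\geq cM$. For $i=0,\dots,k$ let
$s_{i}$ be the first $s$ at which
$\theta^{*}(a_{s})=-\kappa_{1}+2i\omega_{M}$. By Lemma \ref{test} (iv)
these numbers exist and increase. So $s_{i+1}-s_{i}\leq1/k$ for some $i$.
With $\theta=-\kappa_{1}+(2i+1)\omega_{M}$ set
$$
\tilde a_{s}=R_{M,\theta}\,a_{s_{i}+s(s_{i+1}-s_{i})}.
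$$
By \eqref{amplify}, $\tilde a_{0}$ is negative and $\tilde a_{1}$ is
positive.

Equivalence is preserved by insertion, provided that in a ball of radius
$\ell$ centered at $z$ the drift is rescaled to $\ell^{-1}b((x-z)/\ell)$.
This multiplies its $L_{p}$-norm by $\ell^{d/p-1}$. Here there are $2M-1$
disjoint balls with $\ell=\mu c_{0}M^{-2}$. Hence the cost of
$\tilde a_{s}$ is at most
$$
Ck^{-1}(2M)^{1/p}(\mu c_{0}M^{-2})^{d/p-1}\leq N(d,p)\,M^{(p-2d+1)/p}\,C .
$$
Fix $M=M(d,p)$ so that this is at most $C/2$, and iterate.

For this $M$ only finitely many values of $\theta$, and thus finitely many
devices $A$ from Theorem \ref{machine}, can occur. Every value of every
device produced is a value of one of these or of the initial family. So a
single $\delta$ serves for all iterations.
\end{proof}

To prove Theorem \ref{t4}, take $a=a_{0}$ from Lemma \ref{switch} and $b$
such that $(a,b)$ is equivalent to $a_{1}$. Then $u=u_{a_{0}}$ and
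$v=u_{a_{1}}\circ\Psi$, so $v-u\geq2\kappa$ on $\partial B_{2}$. \qed

\section{Proof of Theorem \ref{t2}}\label{s8}

We use an automaton made of two walks. The first lives on the odd numbers
$-4M+1,\dots,-1$ and starts at $-2M+1$. The second lives on the even
numbers $-2M,\dots,2M$. The final states are $-4M+1$ and $-2M$, both
negative, and $2M$, which is positive. We put $j^{\pm}=j\pm2$, except that
$(-1)^{+}=0$. Thus a success of the first walk launches the second.
Renumber the states in increasing order, and let $J$ be the set of
ordinary states of the second walk.

Apply Theorem \ref{machine} with $\theta=0$, $T=2M^{2}$, and
$\eta=e^{-\kappa_{1}M/2}$. Let $G(s,a)$ be the device obtained by
inserting a device $s$ at the ordinary states outside $J$ and a device $a$
at those in $J$. We can fix $M=M(d)$ so large that the following holds.

\smallskip
(A) If $s$ is positive and $a$ is positive (negative), then $G(s,a)$ is
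positive (negative).

(B) If $s$ is negative and $a$ is arbitrary, then the diffusion
$(G(s,a),0)$ started on $\partial B_{2}$ makes on average at most $1/2$
crossings in total at the $\psi_{j}$, $j\in J$, before leaving $B_{3}$.
\smallskip

Indeed, (A) follows from \eqref{ruin}, since $|m|\geq\kappa_{1}/4$ for
positive and negative devices. In (B), the probability of at least one
such crossing is at most $3e^{-\kappa_{1}M/2}$ by Theorem \ref{machine}
(ii). Each crossing displaces the process by at least $\mu r$, and the
process is a martingale in $B_{3}$. So the conditional mean number of
crossings is at most $9(\mu r)^{-2}\leq NM^{4}$, and (B) follows.

For a word $w=(j_{1},\dots,j_{k})\in J^{k}$ write
$\psi_{w}=\psi_{j_{1}}\circ\dots\circ\psi_{j_{k}}$, and let
$$
\cC=\bigcap_{k}\bigcup_{w\in J^{k}}\psi_{w}(\bar B_{1}).
$$
This is a Cantor set of measure zero. Take $\delta$ from Lemma
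\ref{switch} and decrease it so that the device $A$ underlying $G$ is
$\bS_{\delta}$-valued.

Let $(s_{k},\beta_{k})$, $k\geq0$, be pairs in which $s_{k}$ is an
$\bS_{\delta}$-valued device, and suppose that $(s_{k},\beta_{k})$ is
equivalent to a device $s'_{k}$. Define
$$
a=G(s_{0},G(s_{1},G(s_{2},\dots)))\quad\text{outside }\cC,
\qquad a=\Id\quad\text{on }\cC .
$$
In each ball containing a copy of $s_{k}$, let $b$ be the rescaled copy of
$\beta_{k}$. Elsewhere let $b=0$. Then $a,b$ are smooth outside $\cC$ and
\begin{equation}\label{norm}
\|b\|_{p}\leq\sum_{k}N^{k+1}\|\beta_{k}\|_{p},\qquad N=N(d,p).
\end{equation}

\begin{lemma}\label{dichotomy}
Suppose that the series in \eqref{norm} converges. If all $s'_{k}$ are
positive, then $(a,b)$ is not well posed. If all $s'_{k}$ are negative,
then $(a,b)$ is well posed.
\end{lemma}

\begin{proof}
Fix an $\bS_{\delta}$-valued device $\hat a$. Let
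$a_{n}=G(s_{0},\dots,G(s_{n-1},\hat a)\dots)$, and let $b_{n}$ be the part
of $b$ coming from $\beta_{0},\dots,\beta_{n-1}$. These coefficients are
smooth, $a_{n}\to a$ (a.e.), and $b_{n}\to b$ in $L_{d}$. The pair
$(a_{n},b_{n})$ is equivalent to
$$
a_{n}'=G(s'_{0},\dots,G(s'_{n-1},\hat a)\dots).
$$
The diffeomorphism involved preserves all the balls $\psi_{w}(B_{2})$ and
$\psi_{w}(B_{3})$.

Suppose that all $s'_{k}$ are positive. Take $\hat a$ first positive and
then negative. By (A), $a_{n}'$ has the sign of $\hat a$. Let $|x|=2$ and
let $\tau$ be the exit time from $B_{3}$. By Lemma \ref{known} we obtain
two limit laws $P^{\pm}\in\Pi_{x}(a,b)$. Under them $\tau$ is finite, and
near $\partial B_{3}$ the process is a Brownian motion. So $x_{\tau}$ is
an almost surely continuous functional of the path. Therefore
$\pm(E^{\pm}g(x_{\tau})-g(x))\geq\kappa$, and $P^{+}\neq P^{-}$.

Now suppose that all $s_{k}'$ are negative, and let $x\notin\cC$. Choose
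$k_{0}$ such that $x\notin\psi_{w}(\bar B_{3})$ for all $w\in J^{k_{0}}$,
and take $R>3+|x|$. For the diffusion $(a_{n},b_{n})$ issued from $x$, let
$Z_{k}$ be the total number of crossings at the $\psi_{w}$, $w\in J^{k}$,
before the exit from $B_{R}$. These numbers can be computed from the
equivalent diffusion $(a_{n}',0)$, which is a martingale. Hence
$EZ_{k_{0}}\leq R^{2}(\mu r)^{-2k_{0}}$. For $k_{0}\leq k<n$, each
crossing of level $k+1$ takes place during a crossing of level $k$. So (B)
gives $EZ_{k+1}\leq EZ_{k}/2$.

Thus the set $\cC_{n}=\bigcup_{w\in J^{n}}\psi_{w}(\bar B_{2})$ is hit
before the exit from $B_{R}$ with probability at most $N2^{-n}$, where $N$
is independent of $n$. Outside $\cC_{n}$ we have $(a,b)=(a_{n},b_{n})$.
Hence every element of $\Pi_{x}(a,b)$ agrees with this smooth diffusion
until $\cC_{n}$ is hit. Letting $n\to\infty$ and then $R\to\infty$, we see
that $\Pi_{x}(a,b)$ has exactly one element.

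It remains to consider $x\in\cC$. Take $\lambda>0$ and
$f\in C_{0}^{\infty}$, and let $u_{n}(y)$ be $\cE(f)$ for the diffusion
$(a_{n},b_{n})$ issued from $y$. By the Krylov--Safonov H\"older estimate,
which holds for drifts bounded in $L_{d}$ \cite{Sa10}, a subsequence of
$u_{n}$ converges locally uniformly to a bounded continuous function $u$.
By Lemma \ref{known} (ii), for $y\notin\cC$ the number $u(y)$ equals
$\cE(f)$ for the unique element of $\Pi_{y}(a,b)$. Take any
$P\in\Pi_{x}(a,b)$. By \eqref{aleks}, $P(x_{t}\in\cC)=0$ for almost all
$t$. Conditioning at such a time gives
$$
E\int_{t}^{\infty}e^{-\lambda s}f(x_{s})\,ds=e^{-\lambda t}Eu(x_{t}).
$$
Letting $t\downarrow0$, we find $\cE(f)=u(x)$. So the one-dimensional
distributions are unique for all starting points, and $(a,b)$ is well
posed.
\end{proof}

We now finish the proof of Theorem \ref{t2}. By Lemma \ref{switch} we can
choose negative $s_{k}$, positive $s_{k}'$, and $\beta_{k}$ so small that
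the sum in \eqref{norm} is at most $\varepsilon$. Then $(a,b)$ is not well
posed by Lemma \ref{dichotomy}. The same lemma, applied to the pairs
$(s_{k},0)$, shows that $(a,0)$ is well posed. This gives (i). Choosing
$s_{k}$ positive and $s'_{k}$ negative gives (ii). \qed

\end{document}
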